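\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\bD{\mathbf{D}}
\def\e{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\dd{\,\mathrm{d}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\norm#1{\|#1\|}
\def\tnorm#1{|\!|\!|#1|\!|\!|}
\def\ps#1#2{\langle#1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Lagrangian flow and scalar mixing for the two-dimensional\\
Navier--Stokes equations with space-time white noise}
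\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the stationary solution of the Navier--Stokes equations on the
two-dimensional torus driven by space-time white noise, which is only a
distribution, has exactly one particle trajectory through each point. The
trajectories form a flow of area-preserving H\"older homeomorphisms. This flow
takes a typical pair at small distance $r$ to distance
$r^{\exp(-\lambda t)+o(1)}$, for an explicit constant $\lambda$. Passive scalars
are mixed exponentially fast, uniformly in the diffusivity $\kappa$, and are
dissipated abruptly at time $\lambda^{-1}\log\log(1/\kappa)$. Batchelor's
logarithmic law is replaced by a doubly logarithmic one. The proofs rely on a
forward-backward martingale decomposition, applied to pairs of particles and to
operator-valued observables.
\end{abstract}

\leftline{\small 2020 {\it Mathematics Subject Classification.\/}
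60H17, 76F25 (primary), 35Q30, 37A25, 60H50 (secondary).}

\section{Introduction}
\label{sec_intro}

The transport of matter by an incompressible fluid is described by the two
equations
\begin{equation}
\label{eq:transport}
 \dot X_t = u(t,X_t)\;, \qquad\qquad
 \partial_t\theta + u\cdot\nabla\theta = \kappa\Delta\theta\;.
\end{equation}
Here $u$ is the velocity of the fluid, $X_t$ is the position of a tracer
particle, and $\theta$ is a scalar with diffusivity $\kappa\ge0$, such as a
temperature or the concentration of a dye. A standard model for a randomly
stirred fluid on $\T^2=(\R/2\pi\Z)^2$ is the stochastic Navier--Stokes system
\begin{equation}
\label{eq:NS}
 \partial_t u + u\cdot\nabla u + \nabla p = \nu\Delta u + \sigma\dot W\;,
 \qquad \nabla\cdot u=0\;,
\end{equation}
where $\nu,\sigma>0$, the noise $\dot W$ is white in time, and $u$ and $\dot W$
have zero spatial mean.

If the noise is regular enough in space for $u$ to be of class $C^3$,
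then~\eqref{eq:transport} is well understood. Bedrossian, Blumenthal and
Punshon-Smith proved that the particle flow is chaotic~\cite{BBP1}, that scalars
are mixed exponentially fast~\cite{BBP2}, and that they are dissipated on the
time scale $\log(1/\kappa)$~\cite{BBP3}. They also established Batchelor's
law~\cite{Bat,BBP4}, by which a forced scalar carries a variance of order
$\log N$ on wave numbers up to $N$. For degenerate noise, see~\cite{CR}.

Much less is known when $\dot W$ is space-time white noise, a case that arises
as a limit of point vortex systems~\cite{FL}. The system~\eqref{eq:NS} then
preserves a Gaussian measure $\mu$, the enstrophy measure, and it is globally
well-posed for $\mu$-almost every initial condition by a theorem of Da Prato and
Debussche~\cite{DPD}; see also~\cite{AC,AF}. However, the velocity is a
log-correlated distribution which has no point values. To our knowledge, it has
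remained open whether this fluid has a particle flow at all.

There is hope for such a flow because integration in time improves the spatial
regularity of a parabolic random field. This gain is what makes certain
counterterms unnecessary in the coupled SPDE--ODE systems of~\cite{BK}.
In~\eqref{eq:NS}, the Fourier mode $k$ has size $|k|^{-1}$ and correlation time
$|k|^{-2}$, so its integral over a unit time has size $|k|^{-2}$. The integrated
field is thus H\"older continuous of every order below $1$, and no better.

This is exactly the borderline between two regimes that were recently
identified for synthetic velocity fields. When the effective exponent is larger
than $1$, Colombo, Hess-Childs and Rowan~\cite{CHR} proved uniqueness of
trajectories for a class of random H\"older fields. When it is smaller than $1$,
Luongo and Pappalettera~\cite{LP} proved anomalous dissipation and path-by-path
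non-uniqueness for a class of Gaussian Ornstein--Uhlenbeck fields. At the
borderline, the results we know of concern Kraichnan's model, in which the
velocity is Gaussian and white in time. Bagnara and Grotto~\cite{BG} determined
the Sobolev regularity of non-diffusive scalars in that model, using a closed
equation for their mean spectrum. As for deterministic log-Lipschitz
fields~\cite{BC}, positive regularity deteriorates in time.

In this paper we treat the borderline case for the nonlinear
system~\eqref{eq:NS}, for all $\nu$ and $\sigma$. We construct the flow, show
that its trajectories are unique, and prove exponential mixing. We then obtain
sharp asymptotics for the separation of particles, the dissipation time and the
cumulative spectrum. All three are governed by the constant
\begin{equation}
\label{eq:lambda}
 \lambda = \frac{\sigma^2}{16\pi\nu^2}\;.
\end{equation}

The main obstacle is that neither of the usual tools is available. The flow is
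not Lipschitz, so we cannot use Lyapunov exponents, and the velocity has memory,
so there is no closed equation for the spectrum. We use instead the
forward-backward martingale decomposition of Lyons and Zheng~\cite{LZ}, which
was brought to singular SPDEs by Gubinelli and Jara~\cite{GJ}. The nonlinearity
cancels in this decomposition. By incompressibility, it also applies to
particles with uniformly distributed starting points, and yields integrated
estimates in the spirit of~\cite{CDL}. For the sharp results, we add a corrector
to a weighted energy of the scalar. This is the perturbed test function
method~\cite{PSV}, which is applied to such energies in~\cite{LP}. As
in~\cite{BG}, the weight moves in time so as to cancel a logarithmic term. The
new step is to bound the time integral of the remainder in operator norm, by
writing it in terms of two martingales with values in a Schatten class.
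Comparing the resulting estimate with its time reversal also gives the spectral
gap needed for mixing.

We state the results in Section~\ref{sec_res} and recall the properties of the
Galerkin approximation in Section~\ref{sec_gal}. Section~\ref{sec_flow} contains
the H\"older estimates for the flow, Section~\ref{sec_freq} the analysis of high
frequencies, and Section~\ref{sec_gap} the spectral gap. The main results are
deduced in Section~\ref{sec_proof}. Two commutator computations are deferred to
the appendices.

\medskip
\noindent
\textbf{Notations:} Integrals over tori use normalised Lebesgue measure, and
$\norm{\cdot}$ is the $L^2$-norm or the corresponding operator norm. We set
$e_\xi(x)=\e^{\ii\xi\cdot x}$, $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and
$k^\perp=(-k_2,k_1)$. The projection on the modes $|\xi|\le N$ is $\Pi_N$. On a
logarithmic scale we write $P_\Lambda=\Pi_{\exp\Lambda}$ and
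$P_\Lambda^\perp=1-P_\Lambda$. The distance on $\T^2$ is written $|x-y|$. For
maps of $\T^2$, $[X]_\alpha$ is the H\"older seminorm and $d(X,Y)$ the uniform
distance. Constants implied by $\lesssim$ may depend on $\sigma$ and on
parameters declared fixed, but never on $\kappa$ or on a cut-off.

\section{Results}
\label{sec_res}

From now on $\dot W$ is space-time white noise (with respect to the standard
Lebesgue measure), projected on divergence-free fields of mean zero. We denote
by $u$ the stationary solution of~\eqref{eq:NS} with marginal $\mu$. The change
of variables $(t,u,\sigma,\kappa)\mapsto
(\nu t,u/\nu,\sigma\nu^{-3/2},\kappa/\nu)$ allows us to take $\nu=1$. We assume
$\kappa\in[0,1]$ and set
\[
 \lambda=\frac{\sigma^2}{16\pi}\;,\qquad
 \lambda_\kappa=\frac{\lambda}{1+\kappa}\;.
\]

\subsection{The Lagrangian flow}

Let $\rho$ be a smooth, compactly supported probability density on $\R^2$, and
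let $u^\eps$ be the spatial convolution of $u$ with $\eps^{-2}\rho(\cdot/\eps)$.
Given a planar Brownian motion $B$ independent of $u$, let $X^{\eps,\kappa}_t$
be the flow of
\begin{equation}
\label{eq:SDE}
 \dd X_t=u^\eps(t,X_t)\dd t+\sqrt{2\kappa}\dd B_t\;.
\end{equation}
We also want a notion of solution that does not refer to an approximation. Set
$I_{s,t}=\int_s^tu(r,\cdot)\dd r$, which will turn out to be a continuous
function. Following~\cite{Dav,CG}, we call a continuous path $y:[0,T]\to\T^2$ a
\emph{trajectory} if, for some $C,\eta>0$, its lift to $\R^2$ satisfies
\begin{equation}
\label{eq:traj}
 |y_t-y_s-I_{s,t}(y_s)|\le C|t-s|^{1+\eta}
 \qquad\text{for } 0\le s\le t\le T\;.
\end{equation}

\begin{theorem}[Existence and uniqueness of the flow]
\label{thm:flow}
Let $T>0$.
\begin{enumerate}
\item As $\eps\to0$, the maps $X^{\eps,\kappa}_t$ and their inverses converge in
probability, uniformly on $[0,T]\times\T^2$, to area-preserving homeomorphisms
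$X^\kappa_t$ and their inverses. The limits do not depend on $\rho$, and are
H\"older continuous with a deterministic exponent $\alpha(T)>0$. As
$\kappa\to0$, $X^\kappa$ converges in the same sense to $X:=X^0$.
\item Almost surely, for every $x\in\T^2$, the path $t\mapsto X_t(x)$ is a
trajectory, and it is the only one that starts at $x$.
\end{enumerate}
\end{theorem}

No renormalisation is needed, and uniqueness holds among all paths, adapted or
not. The next result shows that the H\"older exponent has to decay in time.

\begin{theorem}[Separation of particles]
\label{thm:pair}
Let $x$ be uniform on $\T^2$ and $z$ a standard Gaussian vector, with $x,z,u$
independent. For every $t>0$,
\[
 \lim_{r\to0}\frac{\log|X_t(x+rz)-X_t(x)|}{\log r}=\e^{-\lambda t}
 \qquad\text{in probability.}
\]
In particular, almost surely, there is no ball on which $X_t$ is H\"older
continuous of an order larger than $\e^{-\lambda t}$.
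\end{theorem}

\subsection{Mixing and dissipation}

For $s\le t$ we define operators on $L^2(\T^2)$ by
\begin{equation}
\label{eq:U}
 U_{s,t}\theta=\theta\circ X^\kappa_s\circ(X^\kappa_t)^{-1}\;,\qquad
 T^\kappa_{s,t}=\E_BU_{s,t}\;,
\end{equation}
where $\E_B$ averages over $B$ only. The first is unitary and the second is a
contraction. We write $U_t=U_{0,t}$ and $\theta^\kappa_t=T^\kappa_{0,t}\theta_0$.
By Theorem~\ref{thm:flow}, $\theta^\kappa_t$ is the limit in $L^2$, in
probability, of the solutions of the scalar equation in~\eqref{eq:transport}
with velocity $u^\eps$. Moreover $\theta^\kappa_t\to\theta^0_t$ as $\kappa\to0$,
so there is no anomalous dissipation. Below, $\theta_0\in L^2$ is deterministic
and has mean zero.

\begin{theorem}[Exponential mixing]
\label{thm:mix}
There exists $\beta>0$ with the following property. For every $\eta>0$ there is
a constant $C$ such that, for all $\theta_0$, $\kappa\in[0,1]$, $N\ge3$ and
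$t\ge0$,
\begin{align}
\label{eq:mix}
 \E\norm{\Pi_N\theta^\kappa_t}^2
 &\le C\bigl(\e^{-(\lambda_\kappa-\eta)t}\log N\bigr)^\beta\norm{\theta_0}^2\;,\\
\label{eq:diss}
 \E\norm{\theta^\kappa_t}^2
 &\le C\bigl(\e^{-(\lambda_\kappa-\eta)t}\log(3/\kappa)\bigr)^\beta
 \norm{\theta_0}^2\qquad\text{if $\kappa>0$}\;.
\end{align}
\end{theorem}

Summing~\eqref{eq:mix} over dyadic $N$ gives
$\E\norm{\theta^\kappa_t}_{H^{-s}}^2\le C_s\e^{-\beta\lambda t/4}\norm{\theta_0}^2$
for every $s>0$. The time at which these bounds become effective is sharp. Set
\begin{equation}
\label{eq:tstar}
 t_*=\frac1\lambda\log\log\bigl(N\wedge\kappa^{-1}\bigr)\;,
\end{equation}
where we allow either $N=\infty$ or $\kappa=0$.

\begin{theorem}[Sharp cascade and dissipation times]
\label{thm:cutoff}
Fix $\theta_0$ and $\delta\in(0,1)$. As $N\wedge\kappa^{-1}\to\infty$,
\[
 \inf_{t\le(1-\delta)t_*}\E\norm{\Pi_N\theta^\kappa_t}^2\to\norm{\theta_0}^2\;,
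 \qquad
 \sup_{t\ge(1+\delta)t_*}\E\norm{\Pi_N\theta^\kappa_t}^2\to0\;.
\]
\end{theorem}

For $\kappa=0$, this says that at a large time $t$ the scalar lives on wave
numbers $\exp(\e^{(\lambda+o(1))t})$. For $N=\infty$, it says that almost all of
its variance is dissipated at time $(1+o(1))\lambda^{-1}\log\log(1/\kappa)$. By
contrast, Lipschitz velocity fields need a time of order at least
$\log(1/\kappa)$, see~\cite{BBP3}.

\subsection{The cumulative spectrum}

Let us add a source $g(x)\dd\widetilde B_t$ to the scalar equation, where
$g\in L^2$ is nonzero with mean zero and $\widetilde B$ is a further independent
Brownian motion. The solution starting from $0$ is
$\vartheta^\kappa_t=\int_0^tT^\kappa_{s,t}g\dd\widetilde B_s$.

\begin{cor}[Doubly logarithmic Batchelor law]
\label{cor:bat}
As $N\wedge\kappa^{-1}\to\infty$,
\[
 \lim_{t\to\infty}\E\norm{\Pi_N\vartheta^\kappa_t}^2
 =(1+o(1))\,\frac{\norm{g}^2}{\lambda}\log\log\bigl(N\wedge\kappa^{-1}\bigr)\;.
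\]
\end{cor}

\begin{remark}
Since $u$ is stationary, the almost sure statements hold for $\mu$-almost every
initial velocity, as in~\cite{DPD}. We do not treat arbitrary initial
velocities, and our argument gives no explicit value of $\beta$. The proofs apply
unchanged to the linear Stokes system, whose solution is a borderline
Ornstein--Uhlenbeck field.~$\lozenge$
\end{remark}

\section{The stationary Galerkin system}
\label{sec_gal}

\subsection{The set-up}

Choose one vector $k$ from each pair $\pm k\in\Z^2\setminus\{0\}$ and set
\[
 v_k(x)=\frac{\sigma}{2\pi}\frac{k^\perp}{|k|^2}\cos(k\cdot x)\;,\qquad
 v_{-k}(x)=\frac{\sigma}{2\pi}\frac{k^\perp}{|k|^2}\sin(k\cdot x)\;.
\]
The Galerkin approximation of~\eqref{eq:NS} is $u^M=\sum_k\omega_kv_k$. Here and
below, the indices $j,k,l$ run over the nonzero lattice vectors of length at
most $M$. The coefficients solve
\begin{equation}
\label{eq:gal}
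 \dd\omega_k=\bigl[-|k|^2\omega_k+b_k(\omega)\bigr]\dd t+\sqrt2\,|k|\dd W_k\;,
 \qquad b_k(\omega)=\sum_{j,l}b_k^{jl}\omega_j\omega_l\;,
\end{equation}
where the $W_k$ are independent Brownian motions and
$b_k^{jl}=-\ps{v_j\cdot\nabla v_l}{v_k}/\norm{v_k}^2$. Integrating by parts and
using $v_j\cdot\nabla v_j=0$, we find
\begin{equation}
\label{eq:b}
 |b_k^{jl}|\lesssim\frac{|k|^2}{|j||l|}\,1_{\{k=\pm j\pm l\}}\;,\qquad
 b_k^{jj}=0\;.
\end{equation}
The generator of~\eqref{eq:gal} is $S+A$, where
\[
 S=\sum_k|k|^2(\partial_k^2-\omega_k\partial_k)\;,\qquad
 A=\sum_kb_k\partial_k\;,\qquad \partial_k=\frac{\partial}{\partial\omega_k}\;.
\]
The truncated Euler equation preserves enstrophy and volume, that is,
$\sum_k\omega_kb_k=\sum_k\partial_kb_k=0$. Hence the standard Gaussian measure
$\mu_M$ is invariant, with $S$ symmetric and $A$ antisymmetric in $L^2(\mu_M)$.
We always start~\eqref{eq:gal} from $\mu_M$.

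We rely on the following known facts. For $s$ large enough, the laws of $u^M$
are tight in $C(\R_+;H^{-s})$, and every limit point is a stationary solution
of~\eqref{eq:NS} with marginal $\mu$~\cite{AC,DPD}. Pathwise uniqueness holds in
this class~\cite{DPD,AF}, so $u^M$ converges in law to $u$. Our arguments only
use that $u$ is a limit point.

In the rest of this section and in Sections~\ref{sec_flow}--\ref{sec_gap}, the
velocity is $u^M$. The flows $X^\kappa$ and the operators~\eqref{eq:U} are those
of $u^M$.

\subsection{Time reversal}

Fix $\tau>0$. The reversed process $\hat\omega_t=\omega_{\tau-t}$ has generator
$S-A$. It therefore solves~\eqref{eq:gal} with $b$ replaced by $-b$, for some
Brownian motions $\widehat W_k$ in its own filtration. Since $b$ is quadratic,
$-\hat\omega$ has the law of $\omega$. Now $(X^\kappa_\tau)^{-1}$ is the
time-$\tau$ flow for the velocity $-u^M(\tau-t)$ and the Brownian motion
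$B_{\tau-t}-B_\tau$. Consequently,
\begin{equation}
\label{eq:rev}
 U_\tau^*\text{ has the same law as }U_\tau\;.
\end{equation}
For a polynomial $G(\omega)$, let
$\cN^G_t=\sqrt2\sum_k|k|\int_0^t\partial_kG(\omega)\dd W_k$, and define
$\widehat\cN^G$ in the same way from $\hat\omega$ and $\widehat W$. We use the
decomposition of~\cite{LZ,GJ} in the following form.

\begin{lemma}
\label{lem:LZ}
For every process $H$ with $C^1$ paths and every $t\le\tau$,
\[
 \int_0^tH_s\,(-SG)(\omega_s)\dd s
 =\frac12\int_0^tH_s\dd\cN^G_s
 +\frac12\int_{\tau-t}^\tau H_{\tau-s}\dd\widehat\cN^G_s\;.
\]
\end{lemma}

\begin{proof}
By It\^o's formula, $\dd\cN^G=\dd G(\omega)-(S+A)G(\omega)\dd s$ and
$\dd\widehat\cN^G=\dd G(\hat\omega)-(S-A)G(\hat\omega)\dd s$. On adding the two
integrals, the terms containing $\dd G$ cancel, and so do those containing $A$.
\end{proof}

The integrals in the lemma are Riemann--Stieltjes integrals. Each of them is an
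It\^o integral as soon as its integrand is adapted to a filtration in which $W$,
respectively $\widehat W$, is a Brownian motion.

\section{H\"older estimates for the flow}
\label{sec_flow}

We treat mollification and diffusion together. A \emph{multiplier} is a family
of continuous functions $m_k:\R_+\to\mathbb{C}$ with $|m_k|\le1$ and
$m_{-k}=\overline{m_k}$. We write $v^m(t,\cdot)$ for the field obtained by
multiplying the $k$th Fourier coefficient of $v$ by $m_k(t)$, and $X^m$ for the
flow of $(u^M)^m$. Two multipliers are \emph{$\eps$-close} if
$|m_k-m'_k|\le\eps|k|$ for all $k$, on the time interval considered.

\begin{prop}[Regularity and stability]
\label{prop:holder}
Fix $p\ge1$. For every $\alpha\in(0,1)$ there exists $\tau>0$ such that, for all
$\eps\in(0,1]$ and all $\eps$-close deterministic multipliers $m,m'$,
\begin{equation}
\label{eq:holder}
 \E\sup_{t\le\tau}\bigl[(X^m_t)^{\pm1}\bigr]_\alpha^p\lesssim1\;,\qquad
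 \E\sup_{t\le\tau}d\bigl((X^m_t)^{\pm1},(X^{m'}_t)^{\pm1}\bigr)^p
 \lesssim\eps^{\alpha p}\;.
\end{equation}
Moreover, for every $\tau>0$ these bounds hold with some $\alpha>0$.
\end{prop}

\begin{proof}
By mollification in time and Fatou's lemma, we may assume that $m,m'$ are $C^1$.
For $z\in\T^2$ set
\[
 \varrho(z)=\tfrac17\bigl(\eps^2+2-\cos z_1-\cos z_2\bigr)^{1/2}\;,\qquad
 \psi(z)=\sqrt{\log(1/\varrho(z))}\;.
\]
Then $\varrho(z)$ is comparable to $|z|+\eps$, we have $\psi\ge1$, and
$|\nabla\psi|\lesssim1/(\varrho\psi)$. For all $x,y$ and $t$,
\begin{equation}
\label{eq:structure}
 \sum_k\frac{|v^m_k(t,x)-v^{m'}_k(t,y)|^2}{|k|^2}
 \lesssim\sum_k\frac{1\wedge|k|^2\varrho(x-y)^2}{|k|^4}
 \lesssim(\varrho\psi)^2(x-y)\;.
\end{equation}
Let $(x,y)$ be uniform on $\T^4$ and independent of $\omega$, and put
$Z_t=X^m_t(x)-X^{m'}_t(y)$. Then
\[
 \psi(Z_t)-\psi(Z_0)=\sum_k\int_0^tH_k\,\omega_k\dd s\;,\qquad
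 H_k(s)=\nabla\psi(Z_s)\cdot
 \bigl[v^m_k(s,X^m_s(x))-v^{m'}_k(s,X^{m'}_s(y))\bigr]\;,
\]
and $\sum_k|k|^{-2}H_k^2\lesssim1$ by~\eqref{eq:structure}.

We apply Lemma~\ref{lem:LZ} to each term, with $G=\omega_k/|k|^2$. The forward
integrands are adapted to the filtration of $\omega$ enlarged by $(x,y)$. Both
flows preserve area, so the pair $(X^m_\tau(x),X^{m'}_\tau(y))$ is again uniform
and independent of $\omega$. The backward integrands are adapted to the
filtration of $\hat\omega$ enlarged by this pair. We thus obtain two continuous
martingales with quadratic variation $\lesssim\tau$. The exponential martingale
inequality gives $c>0$, depending only on $\sigma$, such that
\begin{equation}
\label{eq:gauss}
 \E\iint\e^{c\,\Xi^2/\tau}\dd x\dd y\lesssim1\;,\qquad
 \Xi(x,y)=\sup_{t\le\tau}|\psi(Z_t)-\psi(Z_0)|\;.
\end{equation}

Let $a\in(0,1)$, let $q>4/a$ and take $\tau=c(1-a)/q$. We have
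$a\psi(Z_0)^2\le\psi(Z_t)^2+\Xi^2/(1-a)$, and the same with $0$ and $t$
exchanged. Hence
\begin{equation}
\label{eq:twosided}
 \varrho(Z_t)\le J\varrho(Z_0)^a\;,\qquad
 \varrho(Z_0)\le J\varrho(Z_t)^a\;,
\end{equation}
where $J=\e^{\Xi^2/(1-a)}$ satisfies $\E\iint J^q\lesssim1$. Take $m=m'$, let
$\eps\to0$, and change variables by $X^m_t$ when using the second inequality.
This gives
\[
 \E\sup_{t\le\tau}\iint
 \frac{|(X^m_t)^{\pm1}(x)-(X^m_t)^{\pm1}(y)|^q}{|x-y|^{aq}}\dd x\dd y\lesssim1\;.
\]
We embed the target torus in $\R^4$ and use the Sobolev embedding
$W^{a-2/q,q}\subset C^{a'}$, where $a'=a-4/q$. This yields the first bound
in~\eqref{eq:holder} with exponents $(a',q)$.

For the second bound, fix $x_0$ and average the first inequality
in~\eqref{eq:twosided} over $x,y$ in the ball of radius $\eps$ around $x_0$. We
obtain
\[
 |X^m_t(x_0)-X^{m'}_t(x_0)|\lesssim
 \eps^{a'}\Bigl([X^m_t]_{a'}+[X^{m'}_t]_{a'}+\norm{J}_{L^q(\T^4)}\Bigr)\;.
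\]
For the inverses we use $d(X^{-1},Y^{-1})\le[X^{-1}]_{a'}\,d(X,Y)^{a'}$. The
first assertion follows on taking $a$ close to $1$ and $q$ large.

To treat a given long interval, cut it into $n$ pieces on which~\eqref{eq:holder}
holds with $\alpha=\frac12$ and $p=1$, which is possible by stationarity. Let $L$
be one plus the sum of the corresponding H\"older constants and of the distances
divided by $\eps^{1/2}$, so that $\E L\lesssim1$. We iterate the inequalities
\[
 [f\circ g]_{\alpha/2}\le[f]_{1/2}[g]_\alpha^{1/2}\;,\qquad
 d(f\circ g,f'\circ g')\le[f]_{1/2}\,d(g,g')^{1/2}+d(f,f')\;.
\]
They give both estimates pathwise, with exponent $2^{-n}$ and a constant
$\lesssim L^2$. Distances on $\T^2$ are bounded, so the right-hand sides may be
raised to the power $1/(2p)$. This proves~\eqref{eq:holder} with
$\alpha=2^{-n}/(2p)$.
\end{proof}

The proposition also applies to diffusive flows, by conditioning on $B$. Indeed,
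\begin{equation}
\label{eq:shift}
 X^\kappa_t=w_t+X^m_t\;,\qquad\text{where }w_t=\sqrt{2\kappa}\,B_t
 \text{ and }m_k(t)=\e^{\ii k\cdot w_t}\;.
\end{equation}

\section{Transport of high frequencies}
\label{sec_freq}

Let $\mathcal{F}_s$ be generated by $\omega$ and $B$ up to time $s$. In this
section we show that, in a time $\tau$, the flow multiplies the logarithm of a
large wave number by $\e^{\lambda_\kappa\tau}$.

\begin{prop}[Drift of the spectrum]
\label{prop:drift}
Fix $\eta,T>0$. There exist $R,\Lambda_0\ge1$ such that the following holds for
all $\kappa\in[0,1]$, $s\ge0$, $\tau\in[0,T]$, $\Lambda\ge\Lambda_0$ and
$M\ge\e^{R\Lambda}$. Let $U=U_{s,s+\tau}$ and
$\Lambda_\pm=\Lambda\e^{\lambda_\kappa\tau\pm\eta}$. For every
$\mathcal{F}_s$-measurable $\theta\in L^2(\T^2;\mathbb{C})$ with
$\norm{\theta}\le1$,
\begin{align}
\label{eq:drift-}
 \E\norm{P_{\Lambda_-}U\theta}^2
 &\le\E\norm{P_\Lambda\theta}^2+\Lambda^{-1/3}\E\norm{\theta}^2+\e^{-\Lambda}\;,\\
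\label{eq:drift+}
 \E\norm{P^\perp_{\Lambda_+}U\theta}^2
 &\le\E\norm{P^\perp_\Lambda\theta}^2+\Lambda^{-1/3}\E\norm{\theta}^2
 +\e^{-\Lambda}\;.
\end{align}
\end{prop}

\begin{remark}
\label{rem:det}
For deterministic $\theta$ of any norm, homogeneity allows us to replace the two
error terms by $2\Lambda^{-1/3}\norm{\theta}^2$. By~\eqref{eq:rev}, the estimates
then hold for $U^*$ as well.~$\lozenge$
\end{remark}

\subsection{Operator-valued martingales}

Let $p$ be an even integer. For a self-adjoint operator $F$ let
$\norm{F}_p=(\tr F^p)^{1/p}$, and for a random one let
$\tnorm{F}=(\E\tr F^p)^{1/p}$. In the next lemma, $F_k(t)$ and $F_{jl}(t)$ are
deterministic self-adjoint operators. Their kernels are trigonometric
polynomials of bounded degree, with coefficients that are $C^1$ in $t$. Their
norms include a supremum over $t\le T$.

\begin{lemma}
\label{lem:op}
Uniformly in $p$ and $\tau\le T$, we have
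$\tnorm{\sum_k\omega_kF_k}^2\le p\sum_k\norm{F_k}_p^2$ and
\begin{align}
\label{eq:op1}
 \Big|\!\Big|\!\Big|\int_0^\tau U_t^*\sum_k\omega_kF_k\,U_t\dd t
 \Big|\!\Big|\!\Big|^2
 &\lesssim p\sum_k\frac{\norm{F_k}_p^2}{|k|^2}\;,\\
\label{eq:op2}
 \Big|\!\Big|\!\Big|\int_0^\tau U_t^*\sum_{j,l}
 (\omega_j\omega_l-\delta_{jl})F_{jl}\,U_t\dd t\Big|\!\Big|\!\Big|^2
 &\lesssim p^2\sum_{j,l}\frac{\norm{F_{jl}}_p^2}{|j|^2+|l|^2}\;.
\end{align}
\end{lemma}

\begin{proof}
We first recall an inequality of noncommutative Khintchine type~\cite{TJ,Lus}.
Let $\cN=\sum_k\int Y_k\dd W_k$, where the $Y_k$ are adapted and self-adjoint,
and their Hilbert--Schmidt norms have bounded moments of all orders. By It\^o's
formula and H\"older's inequality,
\[
 \frac{\dd}{\dd t}\E\tr\cN^p
 =\frac p2\sum_k\sum_{i=0}^{p-2}\E\tr\bigl(Y_k\cN^iY_k\cN^{p-2-i}\bigr)
 \le\frac{p(p-1)}2\,\tnorm{\cN}^{p-2}\sum_k\tnorm{Y_k}^2\;.
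\]
Therefore
\begin{equation}
\label{eq:khin}
 \tnorm{\cN_\tau}^2\le p\int_0^\tau\sum_k\tnorm{Y_k(t)}^2\dd t\;.
\end{equation}
Constant integrands and $\tau=1$ give the first claim, since the $\omega_k$ are
independent standard Gaussians at any fixed time.

For the other two claims we condition on the path $w$ in~\eqref{eq:shift}. By
approximation and Fatou's lemma we may take $w$ to be $C^1$. Then
$U_t^*e_\xi=e_\xi\circ X^\kappa_t$ is $C^1$ in $t$, and so are $U_t^*F_kU_t$ and
$U_t^*F_{jl}U_t$. Both integrands are of the form $U_t^*(-SG)U_t$, with
\[
 G=\sum_k\frac{\omega_k}{|k|^2}F_k\;,\qquad\text{respectively}\qquad
 G=\sum_{j,l}\frac{\omega_j\omega_l-\delta_{jl}}{|j|^2+|l|^2}F_{jl}\;.
\]
Put $V_t=U_{\tau-t,\tau}$, so that $U_{\tau-t}=V_t^*U_\tau$. By
Lemma~\ref{lem:LZ}, applied term by term, the integral equals
\[
 \frac1{\sqrt2}\sum_k|k|\int_0^\tau U_t^*\,\partial_kG(t,\omega_t)\,U_t\dd W_k
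 +\frac1{\sqrt2}\,U_\tau^*\biggl[\sum_k|k|\int_0^\tau
 V_t\,\partial_kG(\tau-t,\hat\omega_t)\,V_t^*\dd\widehat W_k\biggr]U_\tau\;.
\]
Here $U_t$ is adapted to $\omega$ and $V_t$ is adapted to $\hat\omega$. The norm
$\tnorm{\cdot}$ is invariant under conjugation by random unitary operators.
By~\eqref{eq:khin}, the squared norm of the integral is thus
$\lesssim p\sup_t\sum_k|k|^2\tnorm{\partial_kG}^2$. In the first case this
is~\eqref{eq:op1}. In the second case
$\partial_kG=\sum_l\omega_l(F_{kl}+F_{lk})/(|k|^2+|l|^2)$, and the first claim
gives~\eqref{eq:op2}.
\end{proof}

\subsection{Commutators}

Fix a smooth function $h:\R\to[0,1]$, equal to $1$ on $(-\infty,c_1]$ and to $0$
on $[c_2,\infty)$, where $0<c_1<c_2$. Let $\ph=\ph_t$ be the Fourier multiplier
with symbol
\[
 \ph_t(\xi)=h\bigl(\e^{-\lambda_\kappa t}\Lambda^{-1}\log|\xi|\bigr)\;,\qquad
 \ph_t(0)=1\;.
\]
For $t\le T$ it is supported in $|\xi|\le n:=\e^{R\Lambda}$, where
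$R=c_2\e^{\lambda T}$, and
\begin{equation}
\label{eq:symbol}
 |\nabla^i\ph(\xi)|+|\nabla^i\partial_t\ph(\xi)|
 \lesssim\Lambda^{-1}\langle\xi\rangle^{-i}\;,\qquad i=1,2,3\;.
\end{equation}
We introduce the skew-symmetric operators $D_k=v_k\cdot\nabla$, and set
\[
 \chi_k=[D_k,\ph]\;,\qquad K=\Lambda^4\;,\qquad
 \cL\ph=\frac1{1+\kappa}\sum_{|k|>K}\frac{[D_k,\chi_k]}{|k|^2}\;.
\]

\begin{lemma}
\label{lem:comm}
For large $\Lambda$ and all $k,l$,
\[
 \norm{\chi_k}+\norm{\partial_t\chi_k}\lesssim\frac1\Lambda\;,\qquad
 \norm{[D_l,\chi_k]}\lesssim\frac{|k|}{|l|}+\Bigl(1\wedge\frac n{|l|}\Bigr)\;.
\]
\end{lemma}

\begin{lemma}
\label{lem:main}
For large $\Lambda$ and $M\ge n$, we have
$\norm{\partial_t\ph+\cL\ph}\lesssim\Lambda^{-1}\log\Lambda$.
\end{lemma}

These lemmas are proved in Appendices~\ref{app_comm} and~\ref{app_main}. The
second one determines the value of $\lambda$. It is a lattice counterpart, for
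our weights, of the expansion in~\cite[Lemma~2.4]{BG}.

\subsection{Proof of Proposition~\ref{prop:drift}}

By stationarity we may label the initial time $s$ by $0$. Let $p$ be the even
integer in $[\Lambda,\Lambda+2)$. The operators in Lemma~\ref{lem:comm} are
self-adjoint and have rank $\lesssim n^2$. Since $n^{2/p}\lesssim1$, the bounds
of that lemma also hold in the norm $\norm{\cdot}_p$.

The process $\theta_t=U_t\theta$ solves
$\dd\theta_t=(-\sum_l\omega_lD_l+\kappa\Delta)\theta_t\dd t
-\sqrt{2\kappa}\,\nabla\theta_t\cdot\dd B_t$ in the weak sense. Define the
corrector
\[
 \Psi=\frac1{1+\kappa}\sum_{|k|>K}\frac{\omega_k}{|k|^2}\,\chi_k\;.
\]
The quantity $\ps{\theta_t}{(\ph+\Psi)\theta_t}$ involves only finitely many
Fourier modes of $\theta_t$. By It\^o's formula, its increment is a
square-integrable martingale plus $\int\ps{\theta_t}{\cR\theta_t}\dd t$, where
\[
 \cR=\partial_t(\ph+\Psi)+\sum_l\omega_l[D_l,\ph+\Psi]+(S+A)\Psi
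 +\kappa\sum_{i=1}^2[\partial_{x_i},[\partial_{x_i},\Psi]]\;.
\]
We have $S\omega_k=-|k|^2\omega_k$ and
$\sum_i[\partial_{x_i},[\partial_{x_i},\chi_k]]=-|k|^2\chi_k$. Hence $S\Psi$ and
the last term together cancel the modes $|l|>K$ of $\sum_l\omega_l[D_l,\ph]$.
Using $b_k^{jj}=0$, we are left with
\begin{equation}
\label{eq:R}
 \cR=(\partial_t\ph+\cL\ph)+\partial_t\Psi+\sum_{|k|\le K}\omega_k\chi_k
 +\sum_{j,l}(\omega_j\omega_l-\delta_{jl})Q_{jl}\;,
\end{equation}
where
\[
 (1+\kappa)Q_{jl}=1_{\{|j|>K\}}\frac{[D_l,\chi_j]}{|j|^2}
 +\sum_{|k|>K}\frac{b_k^{jl}}{|k|^2}\,\chi_k\;.
\]
Taking expectations, we obtain
\begin{equation}
\label{eq:E}
 \E\ps{\theta_\tau}{\ph_\tau\theta_\tau}-\E\ps{\theta}{\ph_0\theta}
 =\E\ps{\theta}{\cE\theta}\;,\qquad
 \cE=\Psi_0-U_\tau^*\Psi_\tau U_\tau+\int_0^\tau U_t^*\cR U_t\dd t\;.
\end{equation}

We now estimate $\cE$. The first term in~\eqref{eq:R} is bounded by
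Lemma~\ref{lem:main}. By Lemma~\ref{lem:op},
$\tnorm{\Psi}+\tnorm{\partial_t\Psi}\lesssim\sqrt p/(\Lambda K)$.
By~\eqref{eq:op1}, the modes $|k|\le K$ contribute
$\lesssim\Lambda^{-1}\sqrt{p\log K}$. For the last term, \eqref{eq:b} and
Lemma~\ref{lem:comm} give
\[
 \norm{Q_{jl}}_p\lesssim\frac{1_{\{|j|+|l|>K\}}}{|j||l|}
 +\frac{1_{\{|j|>K\}}}{|j|^2}\Bigl(1\wedge\frac n{|l|}\Bigr)\;.
\]
If $|j|+|l|>K$, then $|j|^2+|l|^2\gtrsim K(|j||l|)^{1/2}$. Therefore
\[
 \sum_{j,l}\frac{\norm{Q_{jl}}_p^2}{|j|^2+|l|^2}
 \lesssim\frac1K\sum_{j,l}\frac1{(|j||l|)^{5/2}}+\frac{\log n}{K^2}
 \lesssim\Lambda^{-4}\;,
\]
and by~\eqref{eq:op2} the last term contributes $\lesssim p\Lambda^{-2}$. The
operator norm is bounded by $\norm{\cdot}_p$, so altogether
\[
 \bigl(\E\norm{\cE}^p\bigr)^{1/p}\lesssim\sqrt{\Lambda^{-1}\log\Lambda}\;.
\]
We split according to whether $\norm{\cE}\le\Lambda^{-1/3}$. For large $\Lambda$
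this yields
\begin{equation}
\label{eq:Ebound}
 |\E\ps{\theta}{\cE\theta}|
 \le\Lambda^{-1/3}\E\norm{\theta}^2+\E\bigl(\Lambda^{1/3}\norm{\cE}\bigr)^p
 \le\Lambda^{-1/3}\E\norm{\theta}^2+\e^{-\Lambda}\;.
\end{equation}
If $(c_1,c_2)=(\e^{-\eta},1)$, then $P_{\Lambda_-}\le\ph_\tau$ and
$\ph_0\le P_\Lambda$, so that~\eqref{eq:E} and~\eqref{eq:Ebound}
give~\eqref{eq:drift-}. If $(c_1,c_2)=(1,\e^\eta)$, then $P_\Lambda\le\ph_0$ and
$\ph_\tau\le P_{\Lambda_+}$. Since $U$ is unitary, this
gives~\eqref{eq:drift+}.\qed

\section{Spectral gap of the two-point motion}
\label{sec_gap}

Proposition~\ref{prop:drift} says nothing about low frequencies. As
in~\cite{DKK,BBP2}, we control them through the motion of two particles.

Let $\kappa\in(0,1]$. Consider two particles carried by $u^M$ and driven by
independent Brownian motions. Together with $\omega$, their positions $(x,y)$
form an elliptic diffusion with generator
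\[
 S+A+\sum_k\omega_k\bD_k+\kappa\Delta_{x,y}\;,\qquad
 \bD_k=v_k(x)\cdot\nabla_x+v_k(y)\cdot\nabla_y\;.
\]
We denote its semigroup by $\cP_t$. In this section, norms and scalar products
refer to the invariant measure $\mu_M\otimes\dd x\dd y$. The adjoint generator is
obtained by changing the signs of $A$ and of the $\bD_k$. For smooth bounded $f$
and $f_t=\cP_tf$ we have
\begin{equation}
\label{eq:energy}
 \norm{f_t}^2+2\int_0^t\cD(f_s)\dd s=\norm{f}^2\;,\qquad
 \cD(f)=\sum_k|k|^2\norm{\partial_kf}^2+\kappa\norm{\nabla_{x,y}f}^2\;.
\end{equation}
The integration by parts is justified by inserting cut-off functions of
$|\omega|$, which are annihilated by $A$. Let $\bar f$ be the average of $f$ over
$\omega$. The Gaussian Poincar\'e inequality gives $\norm{f-\bar f}^2\le\cD(f)$.

\begin{prop}[Uniform spectral gap]
\label{prop:gap}
There exist $\gamma,M_0,R>0$ such that
$\norm{\cP_tf}\lesssim\e^{-\gamma t}\norm{f}$ for all $f$ of mean zero, all
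$\kappa\in(0,1]$ and all $M\ge M_0\vee\kappa^{-R}$.
\end{prop}

\begin{proof}
Take $R$ from Proposition~\ref{prop:drift} with $T=1$ and $\eta=\lambda/4$. It
suffices to bound the norm of $\cP_2$ on mean-zero functions away from $1$.
Suppose that this fails for every $M_0$. Then there is a sequence of triples
$(\kappa,M,f)$ with $M\to\infty$ and $M\ge\kappa^{-R}$, where $f$ is real, smooth,
bounded, of mean zero and of norm $1$, such that $\norm{f_2}\to1$. All limits
below are taken along this sequence. By~\eqref{eq:energy},
\begin{equation}
\label{eq:Dzero}
 \int_0^2\cD(f_t)\dd t\to0\;.
\end{equation}

\emph{Step 1: low frequencies.} Fix $k$ and a real trigonometric polynomial
$e(x,y)$. Constants in this step may depend on both. Note that
$\sum_l|l|^{-2}\norm{\bD_le}_\infty^2\lesssim1$. By Gaussian integration by parts,
\begin{equation}
\label{eq:test0}
 \frac{\dd}{\dd t}\ps{f_t}{e}
 =-\sum_l\ps{\partial_lf_t}{\bD_le}-\kappa\ps{\nabla f_t}{\nabla e}
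 =O\bigl(\cD(f_t)^{1/2}\bigr)\;.
\end{equation}
In the same way,
\[
 \frac{\dd}{\dd t}\ps{f_t}{\omega_ke}
 =-\ps{f_t}{\bD_ke}-\sum_l\ps{\partial_lf_t}{\omega_k\bD_le}
 +\ps{f_t}{\omega_k(\kappa\Delta-|k|^2)e-b_ke}\;.
\]
By~\eqref{eq:b}, $b_k$ has mean zero and is bounded in $L^2(\mu_M)$ uniformly in
$M$. The Poincar\'e inequality thus shows that the last term is
$O(\cD(f_t)^{1/2})$, and so is $\ps{f_t}{\omega_ke}$. The sum over $l$ obeys the
same bound.

We integrate the last identity against a smooth function of $t$ with integral
$1$ and support in $(0,2)$. We then use~\eqref{eq:Dzero}, as well
as~\eqref{eq:test0} with $\bD_ke$ in place of $e$. This gives
$\ps{f}{\bD_ke}\to0$. Any weak limit point $F\in L^2(\T^4)$ of $\bar f$ therefore
satisfies $\bD_kF=0$ for all $k\ne0$, in the sense of distributions.

At any point with $x\ne y$, the vectors $(v_k(x),v_k(y))$ span $\R^4$. Indeed, a
vector orthogonal to all of them is orthogonal to
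$(\nabla^\perp\phi(x),\nabla^\perp\phi(y))$ for every smooth $\phi$, and hence
vanishes. It follows that $F$ is locally constant off the diagonal. The
complement of the diagonal is connected and $F$ has mean zero, so $F=0$.
Together with~\eqref{eq:test0}, this shows that
\begin{equation}
\label{eq:lowzero}
 \sup_{t\le2}\norm{P^x_\Lambda P^y_\Lambda\bar f_t}\to0
 \qquad\text{for every fixed }\Lambda\;,
\end{equation}
where the superscript indicates the variable on which the projection acts.

\emph{Step 2: high frequencies.} Let $g,g'\in L^2(\T^4)$ have norm at most $1$,
and let $\Lambda\ge\Lambda_0$. Assume that the $x$-frequencies of $g$ satisfy
$\e^\Lambda<|\xi|\le\kappa^{-1}$. We claim that
\begin{equation}
\label{eq:high}
 |\ps{g'}{\cP_1g}|\lesssim\Lambda^{-1/6}\;.
\end{equation}
We have $\ps{g'}{\cP_1g}=\E\ps{g'}{(U^*\otimes\widetilde U^*)g}$, where $U$ and
$\widetilde U$ are the operators $U_1$ of the two particles. Let
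$a=\e^{\lambda/4}\le\e^{\lambda_\kappa-\eta}$. For $i\ge0$, let $P_i$ be the
projection $P_{a^i\Lambda}$ in the variable $x$, and set $g_i=(P_{i+1}-P_i)g$. We
split $g'=P_{i+1}g'+P_{i+1}^\perp g'$. Since $\widetilde U$ is unitary and acts on
$y$ only,
\[
 |\ps{g'}{(U^*\otimes\widetilde U^*)g_i}|
 \le\norm{P_{i+1}U^*g_i}+\norm{P_{i+1}UP_{i+1}^\perp g'}\;.
\]
Both $g_i$ and $P_{i+1}^\perp g'$ are deterministic and annihilated by $P_i$. If
$g_i\ne0$, then $a^i\Lambda\le\log(1/\kappa)$, so that $M\ge\exp(Ra^i\Lambda)$. We
may thus apply~\eqref{eq:drift-} and Remark~\ref{rem:det} for each fixed $y$,
once to $U^*$ and once to $U$. Both terms have expectation
$\lesssim(a^i\Lambda)^{-1/6}$. Summing over $i$ proves~\eqref{eq:high}. The same
bound holds with $x$ and $y$ exchanged.

\emph{Step 3: conclusion.} By~\eqref{eq:Dzero}, we can choose times $s\in[0,1]$
such that $\cD(f_s)+\cD(f_{s+1})\to0$. Then
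\[
 \ps{\bar f_{s+1}}{\cP_1\bar f_s}=\norm{f_{s+1}}^2+o(1)\to1\;.
\]
The part of $\bar f_s$ with frequency above $\kappa^{-1}$ in $x$ or $y$ has
squared norm at most $\cD(f_s)$, and can be discarded. We decompose the rest
according to
$1=P^x_\Lambda P^y_\Lambda+(1-P^x_\Lambda)+P^x_\Lambda(1-P^y_\Lambda)$.
By~\eqref{eq:lowzero} and~\eqref{eq:high}, we get $1\lesssim\Lambda^{-1/6}$. This
is false for large $\Lambda$.
\end{proof}

\section{Proof of the main results}
\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
\emph{Convergence.} If $m_k(t)$ decays rapidly in $k$, uniformly in $t$, then
$X^m$ and its inverse depend continuously on the velocity in $C([0,T];H^{-s})$.
For such multipliers, Proposition~\ref{prop:holder} carries over from $u^M$ to
$u$ by lower semicontinuity.

As in~\eqref{eq:shift}, the flow of~\eqref{eq:SDE} corresponds to
$m_k(t)=\hat\rho(\eps k)\e^{\ii k\cdot w_t}$. Two such multipliers, with the same
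$w$ and parameters $(\rho,\eps)$ and $(\rho',\eps')$, are $C(\eps+\eps')$-close.
By~\eqref{eq:holder}, the flows and their inverses are Cauchy in probability for
the uniform distance. Their limits are independent of $\rho$, inverse to each
other and area-preserving, and they inherit the H\"older bounds. The multipliers
with and without the factor $\e^{\ii k\cdot w_t}$ are $\sup_t|w_t|$-close. Hence,
for some $\alpha=\alpha(T)>0$,
\begin{equation}
\label{eq:kappa}
 \E\sup_{t\le T}d\bigl((X^\kappa_t)^{\pm1},X_t^{\pm1}\bigr)
 \lesssim\kappa^{\alpha/2}\;.
\end{equation}
This proves the first part.

\emph{Existence of trajectories.} Let $I^i_{s,t}$ be the Littlewood--Paley block
of $I_{s,t}$ at frequency $2^i$. For every fixed $p$, uniformly in $x$,
\[
 \norm{I^i_{s,t}(x)}_{L^p(\Omega)}
 \lesssim|t-s|\wedge2^{-i}|t-s|^{1/2}\le2^{-i/2}|t-s|^{3/4}\;.
\]
The bound by $|t-s|$ holds because each block of $u(r,x)$ is Gaussian with
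bounded variance. The other bound follows from Lemma~\ref{lem:LZ} with constant
$H$, on letting $M\to\infty$. Besov embedding and Kolmogorov's criterion give an
almost surely finite $L$ such that
$\norm{I_{s,t}}_{C^{9/20}}\le L|t-s|^{7/10}$ on $[0,T]$. The mollified field
$I^\eps_{s,t}$ satisfies the same bound.

Let $y_t=X^{\eps,0}_t(x)$, let $[y]$ be its $\frac7{10}$-H\"older seminorm in
time, and set $\Upsilon_{s,t}=y_t-y_s-I^\eps_{s,t}(y_s)$. Then
$\Upsilon_{s,t}=o(|t-s|)$ uniformly, and for $s\le r\le t$,
\[
 |\Upsilon_{s,t}-\Upsilon_{s,r}-\Upsilon_{r,t}|
 =|I^\eps_{r,t}(y_r)-I^\eps_{r,t}(y_s)|\le L[y]^{9/20}|t-s|^{203/200}\;.
\]
Repeated bisection gives $|\Upsilon_{s,t}|\lesssim L[y]^{9/20}|t-s|^{203/200}$.
Thus $[y]\lesssim L(1+[y]^{9/20})$, which bounds $[y]$ in terms of $L$ alone. We
let $\eps\to0$ along an almost surely convergent subsequence. This shows that all
paths $X_t(x)$ satisfy~\eqref{eq:traj} with $\eta=\frac3{200}$ and a common
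constant.

\emph{Uniqueness.} We compare with the flow, as in~\cite{Sha}. Write
$X_{s,t}=X_t\circ X_s^{-1}$. For each rational $\alpha<1$, take $\tau$ from
Proposition~\ref{prop:holder}. Almost surely, for all such $\alpha$ and all
$t_0\in\tau\mathbb{N}_0$, the maps $X_{t_0,t}^{-1}$ are $\alpha$-H\"older uniformly
in $t\in[t_0,t_0+\tau]$.

Let $y$ satisfy~\eqref{eq:traj}, where we may assume $\eta\le\frac3{200}$, and
choose $\alpha$ with $\alpha(1+\eta)>1$. Applying~\eqref{eq:traj} to $y$ and to
the flow gives $|y_t-X_{s,t}(y_s)|\le C|t-s|^{1+\eta}$. For $s\le t$ in
$[t_0,t_0+\tau]$ it follows that
\[
 |X_{t_0,t}^{-1}(y_t)-X_{t_0,s}^{-1}(y_s)|
 =|X_{t_0,t}^{-1}(y_t)-X_{t_0,t}^{-1}(X_{s,t}(y_s))|
 \le C'|t-s|^{\alpha(1+\eta)}\;.
\]
Hence $X_{t_0,t}^{-1}(y_t)$ is constant on each of these intervals, and
$y_t=X_t(y_0)$.
\end{proof}

The error made by mollifying is controlled by~\eqref{eq:holder} uniformly in
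$M$. Therefore the flows of $u^M$ converge in law to those of $u$. The same holds
for the scalars $\theta^\kappa_t$ in $L^2$, first for Lipschitz $\theta_0$ and
then by density. Bounds on expected norms of these scalars and of their Fourier
projections can thus be proved for $u^M$ and passed to the limit. In particular,
Remark~\ref{rem:det} applies to $u$.

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Let $Z=X_t(x+rz)-X_t(x)$. Since $U_t^*e_\xi=e_\xi\circ X_t$, Parseval's identity
gives
\[
 \E\,\e^{\ii\xi\cdot Z}
 =\sum_{\zeta\in\Z^2}\e^{-r^2|\zeta|^2/2}\,\E|\ps{e_\zeta}{U_t^*e_\xi}|^2\;.
\]
We apply Remark~\ref{rem:det} with $\Lambda=\alpha\log(1/r)$ and $\eta$ small,
and let $r\to0$. If $\alpha<\e^{-\lambda t}$, then~\eqref{eq:drift+} shows that
the sum tends to $1$, uniformly in $|\xi|\le r^{-\alpha}$. If
$\alpha>\e^{-\lambda t}$, then~\eqref{eq:drift-} shows that it tends to $0$,
uniformly in $|\xi|>r^{-\alpha}$.

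To return to distances we use a Fej\'er kernel, as is also done in~\cite{LP}.
Let
\[
 F_n(y)=\prod_{i=1}^2\Bigl(\frac{\sin(ny_i/2)}{n\sin(y_i/2)}\Bigr)^2\;,\qquad
 n=\lceil r^{-\alpha'}\rceil\;,\quad\alpha'>0\;.
\]
Its Fourier coefficients lie in $[0,n^{-2}]$, sum to $1$, and vanish for
$|\xi|\ge2n$. Moreover $F_n(y)\lesssim(n|y|)^{-2}$, and $F_n(y)\gtrsim1$ for
$|y|\le1/n$. Choose $\alpha$ strictly between $\alpha'$ and $\e^{-\lambda t}$. If
$\alpha'<\e^{-\lambda t}$, we get $\E F_n(Z)\to1$, so that $|Z|\le C/n$ with
probability tending to $1$. If $\alpha'>\e^{-\lambda t}$, we get
$\E F_n(Z)\lesssim r^{-2\alpha}n^{-2}+o(1)\to0$, so that $|Z|>1/n$ with
probability tending to $1$. This proves the limit. The last assertion follows
because $x$ falls in any given ball with positive probability, and it suffices
to consider countably many balls and exponents.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
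Let $\norm{\theta_0}=1$ and $\Theta(t,\Lambda)=\E\norm{P_\Lambda\theta^\kappa_t}^2$.
For the Galerkin system with $\kappa>0$, and for $\xi\ne0$, we have
\[
 \E|\ps{e_\xi}{\theta^\kappa_t}|^2
 =\ps{\theta_0\otimes\overline{\theta_0}}{\cP_t(e_\xi\otimes e_{-\xi})}
 \lesssim\e^{-\gamma t}
\]
by Proposition~\ref{prop:gap}. We let $M\to\infty$, and include $\kappa=0$ by
means of~\eqref{eq:kappa}. This gives
\begin{equation}
\label{eq:low}
 \Theta(t,\Lambda)\lesssim\e^{2\Lambda-\gamma t}\;.
\end{equation}

Next we derive a recursion. Fix $\eta\le\lambda/4$ and let
$a=\e^{\lambda_\kappa-\eta}\in(1,\e^\lambda)$. Consider the Galerkin system, with
$U=U_{t,t+1}$ and the corresponding flow map $Y$, so that $U^*g=g\circ Y$. By
Proposition~\ref{prop:holder}, $\E[Y]_\alpha\lesssim1$ for some $\alpha>0$. We
have $\norm{\nabla P_{a\Lambda}g}_\infty\lesssim\e^{2a\Lambda}\norm{g}$, and
$\norm{P^\perp_{\Lambda'}f}\lesssim\e^{-\alpha\Lambda'}[f]_\alpha$ for any
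function $f$. Hence, for a fixed large $R'\ge1$,
\[
 \E\norm{P_{a\Lambda}UP^\perp_{R'\Lambda}}
 =\E\norm{P^\perp_{R'\Lambda}U^*P_{a\Lambda}}
 \lesssim\e^{(2a-\alpha R')\Lambda}\le\e^{-\Lambda}\;.
\]
Now $\theta^\kappa_{t+1}=\E_BU\theta^\kappa_t$. By Jensen's inequality and the
last bound,
\[
 \Theta(t+1,a\Lambda)
 \le\E\norm{P_{a\Lambda}UP_{R'\Lambda}\theta^\kappa_t}^2+C\e^{-\Lambda}\;.
\]
We apply~\eqref{eq:drift-} to $P_{R'\Lambda}\theta^\kappa_t$ and let
$M\to\infty$. For $\Lambda\ge\Lambda_0$ we obtain
\begin{equation}
\label{eq:rec}
 \Theta(t+1,a\Lambda)
 \le\Theta(t,\Lambda)+\Lambda^{-1/3}\Theta(t,R'\Lambda)+C\e^{-\Lambda}\;.
\end{equation}

Let $\beta=1\wedge(\gamma\e^{-\lambda}/(4\lambda))$ and
$\lambda'=\lambda_\kappa-2\eta\in[0,\lambda]$. We show by induction on
$\lfloor t\rfloor$ that, for a large constant $C_*$,
\begin{equation}
\label{eq:ind}
 \Theta(t,\Lambda)\le C_*\bigl(\Lambda\e^{-\lambda't}\bigr)^\beta
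 \qquad\text{for all }\Lambda\ge1\;.
\end{equation}
For $t<1$ this holds because $\Theta\le1$. Assume it at time $t$, and consider a
level $\Lambda'=a\Lambda\ge1$ at time $t+1$. Let $\Lambda_1\ge\Lambda_0$ be a
large constant.

If $\Lambda'\le\e^\lambda\Lambda_1+\gamma t/4$, then~\eqref{eq:low} gives
$\Theta(t+1,\Lambda')\le C(\Lambda_1)\e^{-\gamma t/2}$. This suffices for large
$C_*$, since $\beta\lambda\le\gamma/2$. Otherwise
$\Lambda\ge\Lambda_1+\beta\lambda t$, so that
$\e^{-\Lambda}\le(\Lambda\e^{-\lambda't})^\beta$. Then~\eqref{eq:rec} gives
\[
 \Theta(t+1,\Lambda')\le C_*\bigl(\Lambda\e^{-\lambda't}\bigr)^\beta
 \bigl[1+R'\Lambda_1^{-1/3}+C/C_*\bigr]\;.
\]
We choose first $\Lambda_1$ and then $C_*$ so that the bracket is at most
$\e^{\beta\eta}$. Since
$\e^\eta\Lambda\e^{-\lambda't}=\Lambda'\e^{-\lambda'(t+1)}$, the induction is
complete. Up to renaming $\eta$, \eqref{eq:ind} is~\eqref{eq:mix}.

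For $\kappa>0$ and a mollified velocity, $\norm{\theta^\kappa_t}$ is nonincreasing
and $2\kappa\int_0^\infty\norm{\nabla\theta^\kappa_s}^2\dd s\le1$. Hence
\[
 \norm{\theta^\kappa_{t+1}}^2
 \le\int_t^{t+1}\norm{\Pi_N\theta^\kappa_s}^2\dd s+\frac1{2\kappa N^2}\;,
\]
and this inequality passes to the limit $\eps\to0$. We take
$N=3\e^{\lambda t}/\kappa$, so that $\log N\le(1+\lambda t)\log(3/\kappa)$.
Then~\eqref{eq:diss} follows from~\eqref{eq:mix} with $\eta/2$ in place of
$\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
Let $\ell=\log(N\wedge\kappa^{-1})=\e^{\lambda t_*}$. By Theorem~\ref{thm:mix}, for
any fixed $\eta>0$ and large $\ell$,
\begin{equation}
\label{eq:tail}
 \E\norm{\Pi_N\theta^\kappa_t}^2
 \lesssim\exp\bigl\{\beta\bigl(\lambda t_*-(\lambda_\kappa-\eta)t\bigr)\bigr\}
 \norm{\theta_0}^2\;.
\end{equation}
Since $\lambda_\kappa\to\lambda$, the second limit follows on taking $\eta$ small.

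For the first limit we may assume, by density, that $\theta_0$ is a
trigonometric polynomial of norm $1$. Choose $\eta$ with
$(\lambda+\eta)(1-\delta)\le\lambda(1-\delta/2)$, and set
$L_i=\ell^{\delta/4}\e^{(\lambda+\eta)i}$. For large $\ell$ we have
$P^\perp_{L_0}\theta_0=0$. We apply~\eqref{eq:drift+} with zero diffusivity and
let $M\to\infty$. For integers $i\ge0$ and $\tau\in[0,1]$, this gives
\[
 \E\norm{P^\perp_{L_{i+1}}\theta^0_{i+\tau}}^2
 \le\E\norm{P^\perp_{L_i}\theta^0_i}^2+2L_i^{-1/3}\;.
\]
Summing over $i$, we find a level $\Lambda_*\lesssim\ell^{1-\delta/4}$ such that
\begin{equation}
\label{eq:stay}
 \E\norm{P^\perp_{\Lambda_*}\theta^0_t}^2\lesssim\ell^{-\delta/12}
 \qquad\text{for all }t\le(1-\delta)t_*\;.
\end{equation}
As $\Lambda_*\le\log N$ for large $\ell$, it remains to compare $\theta^\kappa_t$
with $\theta^0_t$ for these $t$. With $t_i=i\wedge t$, we have
\[
 \theta^\kappa_t-\theta^0_t=\sum_{0\le i<t}T^\kappa_{t_{i+1},t}
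 \bigl(T^\kappa_{t_i,t_{i+1}}-T^0_{t_i,t_{i+1}}\bigr)\theta^0_{t_i}\;.
\]
The part $P^\perp_{\Lambda_*}\theta^0_{t_i}$ is bounded by~\eqref{eq:stay}. The
part $P_{\Lambda_*}\theta^0_{t_i}$ has Lipschitz constant
$\lesssim\e^{2\Lambda_*}$, and we apply~\eqref{eq:kappa} to it with $T=1$. Since
$\kappa\le\e^{-\ell}$, we conclude that
\[
 \E\norm{\theta^\kappa_t-\theta^0_t}
 \lesssim(1+\log\ell)\bigl(\ell^{-\delta/24}+\e^{2\Lambda_*-\alpha\ell/2}\bigr)
 \to0\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bat}]
By It\^o's isometry and stationarity, the limit in $t$ equals
$\int_0^\infty\E\norm{\Pi_NT^\kappa_{0,t}g}^2\dd t$. The integrand is at most
$\norm{g}^2$. By Theorem~\ref{thm:cutoff}, it converges to $\norm{g}^2$ uniformly
on $[0,(1-\delta)t_*]$. By~\eqref{eq:tail}, its integral over
$[(1+\delta)t_*,\infty)$ tends to $0$. The result follows since $\delta$ is
arbitrary.
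\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:comm}}
\label{app_comm}

Let $E_k=|k|^{-2}e_k\,k^\perp\cdot\nabla$. Each $D_k$ is a linear combination of
$E_k$ and $E_{-k}$ with bounded coefficients, so it suffices to treat the $E_k$.
We have $[E_k,\ph]e_\xi=-\ii s_k(\xi)e_{\xi+k}$, where
\[
 s_k(\xi)=\frac{k^\perp\cdot\xi}{|k|^2}\bigl(\ph(\xi+k)-\ph(\xi)\bigr)
 =\int_0^1g_k(\xi+rk)\dd r\;,\qquad
 g_k(\zeta)=\frac{(k^\perp\cdot\zeta)\,k\cdot\nabla\ph(\zeta)}{|k|^2}\;.
\]
Here we used $k^\perp\cdot(\xi+rk)=k^\perp\cdot\xi$. The norm of a weighted shift
is the supremum of its weights, and $|g_k|\lesssim\Lambda^{-1}$
by~\eqref{eq:symbol}. This proves the bound on $\chi_k$. The same argument
applies to $\partial_t\chi_k$.

Next, \eqref{eq:symbol} gives
$|\nabla g_k(\zeta)|\lesssim\Lambda^{-1}\langle\zeta\rangle^{-1}1_{\{|\zeta|\le n\}}$.
We claim that
\begin{equation}
\label{eq:sk}
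 |\zeta|\,|\nabla s_k(\zeta)|\lesssim1_{\{|\zeta|\le n+|k|\}}\;.
\end{equation}
The support is clear. If $|\zeta|\ge2|k|$, the bound holds because
$|\zeta+rk|\ge|\zeta|/2$ for $r\in[0,1]$. If $|\zeta|<2|k|$, it holds because
\[
 \int_\R\frac{1_{\{|\zeta+rk|\le n\}}}{\langle\zeta+rk\rangle}\dd r
 \lesssim\frac{\log n}{|k|}\lesssim\frac{\Lambda}{|k|}\;.
\]
Finally, $[E_l,[E_k,\ph]]$ maps $e_\xi$ to $e_{\xi+k+l}$ times
\[
 \frac{l^\perp\cdot(\xi+k)\,s_k(\xi)-(l^\perp\cdot\xi)\,s_k(\xi+l)}{|l|^2}
 =\frac{l^\perp\cdot k}{|l|^2}s_k(\xi)
 -\int_0^1\frac{l^\perp\cdot(\xi+rl)}{|l|^2}\;l\cdot\nabla s_k(\xi+rl)\dd r\;.
\]
The first term on the right is $\lesssim|k|/|l|$. By~\eqref{eq:sk}, the second is
$\lesssim1\wedge((n+|k|)/|l|)$. This gives the second bound of the lemma.\qed

\section{Proof of Lemma~\ref{lem:main}}
\label{app_main}

The operator $k^\perp\cdot\nabla$ commutes with $\ph$ and with multiplication by
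$c=\cos(k\cdot x)$ and $s=\sin(k\cdot x)$. Moreover
$[c,[c,\ph]]+[s,[s,\ph]]=2\ph-e_k\ph e_{-k}-e_{-k}\ph e_k$. Hence
$[D_k,\chi_k]+[D_{-k},\chi_{-k}]$ is the Fourier multiplier with symbol
\[
 \frac{\sigma^2}{4\pi^2}\frac{(k^\perp\cdot\xi)^2}{|k|^4}
 \bigl(\ph(\xi+k)+\ph(\xi-k)-2\ph(\xi)\bigr)\;.
\]
Set $\Gamma_k(\zeta)=|k|^{-4}(k^\perp\cdot\zeta)^2(k\cdot\nabla)^2\ph(\zeta)$. By
Taylor's formula, $\cL\ph$ has the symbol
\begin{equation}
\label{eq:Lsymbol}
 \cL\ph(\xi)=\frac{\sigma^2}{8\pi^2(1+\kappa)}\sum_{K<|k|\le M}\frac1{|k|^2}
 \int_{-1}^1(1-|r|)\,\Gamma_k(\xi+rk)\dd r\;.
\end{equation}

Consider first the terms with $|k|\ge|\xi|/2$. The line $\xi+\R k$ is at distance
$d_k=|k^\perp\cdot\xi|/|k|\le|\xi|$ from the origin, and on this line
$|\Gamma_k(\zeta)|\lesssim\Lambda^{-1}d_k^2/|\zeta|^2$. The integral
in~\eqref{eq:Lsymbol} is therefore $\lesssim\Lambda^{-1}|\xi|/|k|$. These terms
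contribute $O(\Lambda^{-1})$ in total.

For $|k|<|\xi|/2$ we use
$|\nabla\Gamma_k(\zeta)|\lesssim\Lambda^{-1}\langle\zeta\rangle^{-1}$. The integral
equals $\Gamma_k(\xi)+O(\Lambda^{-1}|k|/|\xi|)$, and the errors again sum to
$O(\Lambda^{-1})$.

Both $\Gamma_k(\xi)$ and $\partial_t\ph(\xi)$ vanish unless
$\e^{c_1\Lambda}\le|\xi|\le n$, so we may now assume this. In particular the
constraint $|k|\le M$ plays no role. Write $\ph(\xi)=H(\log|\xi|)$, so that
$H'=O(\Lambda^{-1})$ and $H''=O(\Lambda^{-2})$. If $\phi$ is the angle between $k$
and $\xi$, then
\[
 \Gamma_k(\xi)=H'\sin^2\phi\,(1-2\cos^2\phi)+H''\sin^2\phi\cos^2\phi\;.
\]
The term in $H''$ contributes $O(\Lambda^{-2}\log n)=O(\Lambda^{-1})$. For the
term in $H'$, comparison with an integral gives
\[
 \sum_{K<|k|<|\xi|/2}\frac{\sin^2\phi\,(1-2\cos^2\phi)}{|k|^2}
 =\frac\pi2\log|\xi|+O(\log K)\;,
\]
since $\int_0^{2\pi}\sin^2\phi\,(1-2\cos^2\phi)\dd\phi=\pi/2$. We conclude that
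\[
 \cL\ph(\xi)=\frac{\sigma^2}{16\pi(1+\kappa)}\,H'\log|\xi|
 +O(\Lambda^{-1}\log\Lambda)\;.
\]
The leading term equals $\lambda_\kappa H'\log|\xi|=-\partial_t\ph(\xi)$, which
proves the lemma.\qed

\end{document}
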